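\documentclass[12pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Definition}[theorem]{Definition}

\newcommand{\E}{\textup{E}}
\renewcommand{\P}{\textup{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cG}{{\cal G}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cT}{{\cal T}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\up}{up}

\begin{document}

\title{Optimal Orders from Very Noisy Information,\\
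and the Thermodynamic Limit of Non-Convex Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study maximum likelihood ranking when comparisons are very noisy.
There are $n$ items with a hidden order $\pi$. Each pair is compared once, and the outcomes are
independently correct with probability $1/2+\la$. An order is optimal if it contradicts as few
outcomes as possible. We obtain first-order asymptotics in two regimes.
\begin{itemize}
\item {\em Weak signal}. There is a universal constant $\kappa$ such that, whenever
$n^{-1/2}\ll\la\ll1$, with high probability every optimal order is at Kemeny distance
\[
(\kappa+o(1))\,n/\la^2
\]
from $\pi$. Only the order of magnitude of the error was known.
\item {\em Critical signal and pure noise}. When $\la\sqrt n$ converges, so does the rescaled optimal
score. In particular, the minimum feedback arc set of a uniformly random tournament has
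$\frac12\binom n2-(c+o(1))n^{3/2}$ arcs for a constant $c>0$. This gives the form of the
asymptotics in a problem of Erd\H{o}s and Moon, whose order of magnitude was found by Spencer.
\end{itemize}
The likelihood is a spin glass with a non-convex covariance, and for such models the existence of
the limiting free energy has been a basic open problem. We prove that the limit exists for
{\em every} mean-field Gaussian spin glass on a finite alphabet, at every temperature, with any number
of species and any external field.

The proof rests on an inequality for arbitrary finite Gaussian families: once the law of the
sampled configuration is prescribed, the free energy is a concave function of the covariance matrix.
\end{abstract}

\section{Introduction}

Suppose that every two teams in a league play once, and that the better team is only slightly more
likely to win. The natural ranking is the one with the fewest upsets. How far is it from the truth?
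How many upsets does it explain away that were really due to luck?

Braverman and Mossel~\cite{BM08,BM09} showed that for a fixed bias this ranking can be computed in
polynomial time, and that it misplaces the average team by a constant number of positions. When the
bias is small the constant is large. Many nearby teams then look almost interchangeable, and the
optimal ranking arranges them so as to fit the noise. To find its error one has to understand the
ground state of a spin glass. This spin glass is of a kind for which even the existence of a limiting
energy was not known. We settle the existence question in general and then return to ranking.

\subsection{Aggregating noisy comparisons}

\subsubsection{The sorting model}

An order on the items $1,\ldots,n$ is a permutation $\si$, where $\si(i)$ is the position of item
$i$. We label the items so that the true order $\pi$ is the identity.

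\begin{Definition}
In the {\em noisy comparisons model} with bias $\la\in[0,1/2)$, the outcomes $q_{ij}\in\{\pm1\}$,
$i<j$, are independent, with $\P[q_{ij}=1]=1/2+\la$. The number of {\em upsets} of an order $\si$ is
\[
\up(\si)=\#\{i<j:\ q_{ij}\neq\sgn(\si(j)-\si(i))\}.
\]
An order is {\em optimal} if it minimizes $\up(\si)$.
\end{Definition}

For $\la>0$ the optimal orders are the maximum likelihood orders. For $\la=0$ the outcomes form a
uniformly random tournament, and $\min_\si\up(\si)$ is the size of its minimum feedback arc set.
We measure error by the Kemeny distance $d_K(\si,\pi)$, which counts the pairs that $\si$ and $\pi$
order differently.

\subsubsection{Related sorting results}

For fixed $\la$, optimal orders have total dislocation $O(n)$ and maximum dislocation
$O(\log n)$~\cite{BM09}. For $\la>1/4$, the same dislocations can be reached in time $O(n\log n)$ by
an order that need not be optimal~\cite{GLLP25}. Mao, Weed and Rigollet~\cite{MWR18} proved that
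the minimax error is of order $\min(n/\la^2,n^2)$ for $\la$ bounded away from $1/2$. Their upper
bound uses a variant of maximum likelihood. Kunisky, Spielman and Yu~\cite{KSY24} studied the
transition at $\la\asymp n^{-1/2}$, and showed that above it ranking by wins attains the optimal
score up to a factor $1-o(1)$. That precision does not separate the score of an optimal order from
the score of the true one.

The case $\la=0$ goes back to Erd\H{o}s and Moon~\cite{EM65}. Spencer~\cite{Spe71,Spe80} proved
that the optimum is $\frac12\binom n2-\Theta(n^{3/2})$, and de la Vega~\cite{dlV83} gave a short proof
of one side with a better constant. We know of no earlier proof that the coefficient of $n^{3/2}$
converges.

\subsection{Mean-field spin glasses}

\subsubsection{The model}

Let $\Sigma$ be a finite set of spins, partitioned into nonempty {\em species}
$\Sigma_1,\ldots,\Sigma_r$. For each $n$, the sites $1,\ldots,n$ are divided among the species.
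Species $s$ has $n_s$ sites, and $n_s/n\to\alpha_s>0$. Let $X_n$ be the set of $x\in\Sigma^n$ that
give every site a spin of its own species. The {\em profile} of $x$ and the {\em overlap} of $x$ and
$y$ are the empirical distributions
\[
\nu_x=\frac1n\sum_{i=1}^n\delta_{x_i},\qquad R_{x,y}=\frac1n\sum_{i=1}^n\delta_{(x_i,y_i)}.
\]

\begin{Definition}\label{def:sg}
A {\em mean-field spin glass} is a sequence of Gaussian processes $(H_n(x))_{x\in X_n}$ with
\[
\E H_n(x)=n\,U(\nu_x),\qquad \textup{Cov}(H_n(x),H_n(y))=n\,\xi(R_{x,y}),
\]
where $U$ and $\xi$ are continuous functions of probability distributions on $\Sigma$ and on
$\Sigma^2$ respectively.
\end{Definition}

External fields, non-uniform priors and planted signals can be placed in $U$. The definition covers
the Sherrington--Kirkpatrick and mixed $p$-spin models, their Potts versions, and bipartite and
multi-species models with arbitrary couplings.

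\subsubsection{Related results on spin glasses}

Guerra and Toninelli~\cite{GT02} proved that the free energy has a limit by an interpolation which
needs $\xi$ to be convex. Under convexity assumptions the limit is given by Parisi's
formula~\cite{Tal06,Pan15,Pan18}.

Without convexity the interpolation has no sign. Mourrat~\cite{Mou21,Mou23} proved a one-sided bound
in terms of a Hamilton--Jacobi equation. Chen and Mourrat~\cite{CM25} related the possible limits to
critical points of an explicit functional. Chen, Issa and Mourrat~\cite{CIM25} identified the limit
for multi-species models with centered $\pm1$ spins. To our knowledge, existence of the limit has
remained open for general spins.

Ranking falls in the open case. If a spin records the approximate position of an item, then
\begin{equation}\label{eq:xi}
\xi(R)=\frac12\sum_{a,b,a',b'}\sgn(b-a)\sgn(b'-a')\,R(a,a')R(b,b').
\end{equation}
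This quadratic form is indefinite, even on symmetric perturbations that preserve the marginals. For
example, it equals $-1$ at $uv^T+vu^T$ with $u=(1,-1,0)$ and $v=(0,1,-1)$.

\subsection{Main Results}

\subsubsection{Noisy comparisons}

Our first result makes the error of maximum likelihood asymptotically exact.

\begin{theorem}\label{thm:weak}
There is a constant $\kappa\in(0,\infty)$ with the following property. If $\la=\la_n\to0$ and
$\la\sqrt n\to\infty$, then with probability $1-o(1)$ every optimal order $\si$ satisfies
\[
d_K(\si,\pi)=(\kappa+o(1))\,\frac{n}{\la^2},\qquad
\up(\pi)-\up(\si)=(2\kappa+o(1))\,\frac n\la .
\]
\end{theorem}

The ratio of the two quantities has a simple meaning. Among the pairs that an optimal order gets
wrong, a fraction $1/2+(1+o(1))\la$ of the outcomes support it. Its mistakes therefore look exactly
as well supported as true relations.

The second result covers all smaller values of $\la$. Let $\zeta_{ij}$ be independent standard
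Gaussians, and put $M_n=\E\max_\si\sum_{i<j}\zeta_{ij}\sgn(\si(j)-\si(i))$.

\begin{theorem}\label{thm:critical}
There is a convex nonincreasing function $\Gamma:[0,\infty)\to[0,\infty)$ such that the following
statements hold whenever $2\la\sqrt n\to\theta$.
\begin{enumerate}[(a)]
\item $\big(\up(\pi)-\min_\si\up(\si)\big)/n^{3/2}\to\Gamma(\theta)$ in probability.
\item If $\theta>0$ and $\Gamma$ is differentiable at $\theta$, which excludes only countably many
values, then with probability $1-o(1)$ every optimal order has
$d_K(\si,\pi)=(-\Gamma'(\theta)+o(1))\,n^2$.
\item With probability $1-o(1)$, the minimum feedback arc set of a uniformly random tournament has
$\frac12\binom n2-(\Gamma(0)+o(1))\,n^{3/2}$ arcs, and
\[
\Gamma(0)=\frac12\,\sup_{n\ge2}\frac{M_n}{n\sqrt{n-1}}>0 .
\]
\end{enumerate}
\end{theorem}

The two regimes are linked by $4\kappa=\lim_{\theta\to\infty}\theta\,\Gamma(\theta)$.

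\subsubsection{General spin glasses}

Both theorems rely on the following one, in which $\xi$ need not be convex.

\begin{theorem}\label{thm:limit}
For every mean-field spin glass, the limits
\[
\lim_{n\to\infty}\frac1n\,\E\log\sum_{x\in X_n}e^{H_n(x)}
\qquad\text{and}\qquad
\lim_{n\to\infty}\frac1n\,\E\max_{x\in X_n}H_n(x)
\]
exist.
\end{theorem}

The first limit also exists for compact spin spaces, see Remark~\ref{rem:compact}.

The main step is an inequality in a fixed finite dimension. Let $X$ be a finite set and let $\mu$
be a probability distribution on $X$ with full support. For a positive semidefinite matrix $Q$
indexed by $X$, let $z\sim N(0,Q)$ and define
\[
J(Q,h)=\E\log\sum_{x\in X}e^{z_x+h_x},\qquad
\Psi_\mu(Q)=\inf_{h\in\R^X}\Big\{J(Q,h)-\sum_{x\in X}\mu_xh_x\Big\}.
\]
At the minimizing $h$, a sample from the Gibbs measure has law $\mu$ after averaging over $z$. Thus
$\Psi_\mu$ is the free energy with this law prescribed. It is a positive temperature version of
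Fernique's functional~\cite{Fer76}.

\begin{theorem}\label{thm:concave}
For every $X$ and $\mu$, the function $\Psi_\mu$ is concave on the cone of positive semidefinite
matrices.
\end{theorem}

Our results concern the optimal orders themselves and do not give an algorithm for finding them. We
also do not obtain a Parisi-type formula for the limits, or the numerical values of $\kappa$ and
$\Gamma(0)$.

\subsection{Techniques}

\subsubsection{Concavity}

The second derivative of $\Psi_\mu$ is a difference of two terms, so concavity amounts to a
Poincar\'e-type inequality. In symmetric situations the difference is the replica polynomial of
Aizenman and Contucci~\cite{AC98}, whose terms cancel to leading order in large systems. The
inequality is therefore needed with its exact constant.

Conditioned on the sampled configuration, the Gaussian field is log-concave. The Brascamp--Lieb
inequality~\cite{BL76} applies, but it misses by a factor of two. We return to the Bochner identity
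behind that inequality, and use vector fields whose Gibbs average is zero. For these fields the term
that is usually discarded supplies the missing factor.

Two earlier works pointed in this direction. A convexity property of the one-spin free energy is
central in~\cite{CIM25}, and it led us to look for Theorem~\ref{thm:concave}. At zero temperature
the theorem resembles the stability of flat Gaussian clusters, which Milman and Neeman~\cite{MN25}
derive from a Bochner formula. We do not use the results of either paper.

\subsubsection{Existence of the limit}

Split a large system into independent blocks of size $n$, at random. The {\em average} covariance of
the split system is nearly that of the large system, by the law of large numbers. By
Theorem~\ref{thm:concave} and Jensen's inequality, the large system has nearly as much free energy
as its blocks, or more. This is the superadditivity that Guerra and Toninelli obtained from
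convexity of $\xi$.

\subsubsection{From spin glasses to rankings}

In the critical window we round positions to finitely many values and apply
Theorem~\ref{thm:limit}. For a stronger signal we cut the true order into intervals whose length is
a large multiple of $\la^{-2}$. Each interval is a critical instance, and a chaining argument shows
that pairs from different intervals contribute little. This gives the optimal score. The distance
from the truth is then found by differentiating the score with respect to a penalty on inversions.

\subsection{Distances between rankings}

Let $\Inv(\si)$ be the set of pairs $i<j$ with $\si(i)>\si(j)$, and write
$d_K(\si)=|\Inv(\si)|=d_K(\si,\pi)$. We will need the following comparison with the total
dislocation.

\begin{claim}[Diaconis and Graham~\cite{DG77}]\label{cl:dg}
Every order $\si$ satisfies $\sum_i|\si(i)-i|\le2\,d_K(\si)$.
\end{claim}

\section{Concavity in the covariance}\label{sec:concave}

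This section proves Theorem~\ref{thm:concave}. It uses nothing about rankings or spins.

Recall the Gaussian interpolation formula. Let $f$ be smooth, with bounded derivatives of all positive
orders. If $z\sim N(0,Q+sA)$ with $Q+sA$ positive definite, then
\begin{equation}\label{eq:heat}
\frac{d}{ds}\,\E f(z)=\frac12\,\E\sum_{i,j}A_{ij}\,\partial_i\partial_jf(z).
\end{equation}
The Hessian of $\log\sum_xe^{z_x+h_x}$ is $\textup{diag}(p)-pp^T$ for a probability vector $p$. Hence,
for all positive semidefinite $Q$ and $Q'$,
\begin{equation}\label{eq:lip}
|J(Q,h)-J(Q',h)|\le\|Q-Q'\|_\infty:=\max_{x,y}|Q_{xy}-Q'_{xy}|.
\end{equation}

\subsection{A Poincar\'e-type inequality}

Assume $|X|\ge2$. Fix $h\in\R^X$ and a positive definite $Q$, and let $\gamma$ be the density of
$N(0,Q)$. Put
\[
f(z)=\log\sum_xe^{z_x+h_x},\qquad p_x(z)=e^{z_x+h_x-f(z)}.
\]
Given $z$, let $x$ and $y$ be independent samples from $p(z)$. We write $\av{\cdot}$ for the average
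over $x,y$ with $z$ fixed, and $\E$ for the average over $z,x,y$. The space $L^2$ consists of the
square-integrable functions of $(x,z)$. All derivatives are taken in $z$, and $Dw$ denotes the matrix
$(\partial_jw_i)_{i,j}$.

Let $e_x$ be the $x$-th basis vector of $\R^X$, and set $\bar x=e_x-p$ and
$C=\av{\bar x\bar x^T}$. Then
\begin{equation}\label{eq:basic}
\nabla\log p_x=\bar x,\qquad D\bar x=-C,\qquad \nabla^2f=C .
\end{equation}
Finally, fix a symmetric matrix $A$ and put $a(x,y)=\bar x^TA\bar y$. This is a bounded function of
$x$, $y$ and $z$.

\begin{proposition}\label{prop:poincare}
Suppose that $\phi\in L^2$ is orthogonal to every function in $L^2$ of the form $b(z)+c(x)$. Then
\begin{equation}\label{eq:poincare}
\big(\E[\phi\,a(x,x)]\big)^2\le2\,\E[\phi^2]\;\E[a(x,y)^2].
\end{equation}
\end{proposition}

We first prove \eqref{eq:poincare} for a special class of functions, and then show that the class is
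large enough. Let $\cT$ be the space of families $v=(v_x)_{x\in X}$ of smooth compactly supported
functions on $\R^X$. For $v\in\cT$ define
\[
w_x=\nabla v_x-\av{\nabla v},\qquad (Lv)(x,z)=\frac{\dv(p_x\gamma\,w_x)}{p_x\gamma}.
\]
For every smooth $\psi$, integration by parts gives
\begin{equation}\label{eq:ibp}
\E[\psi\,Lv]=-\E[w\cdot\nabla\psi].
\end{equation}

\begin{lemma}\label{lem:bochner}
Inequality \eqref{eq:poincare} holds for $\phi=Lv$, for every $v\in\cT$.
\end{lemma}

\begin{proof}
Write $u=Lv$ and $V_x=-\log(p_x\gamma)$. Then $u=\dv w-\nabla V\cdot w$, and
$\nabla^2V=C+Q^{-1}$. Differentiating $u$ gives
\[
w\cdot\nabla u=\sum_{i,j}w_j(\partial_i-\partial_iV)\partial_jw_i-w^T(\nabla^2V)w .
\]
We insert this in \eqref{eq:ibp} with $\psi=u$, and integrate the sum by parts. The result is
Bochner's identity,
\begin{equation}\label{eq:bochner}
\E u^2=\E\tr\big((Dw)^2\big)+\E\,w^T(C+Q^{-1})w .
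\end{equation}

We bound both terms from below using $k(x,y)=w_x\cdot\bar y$. For the second term,
$\av{w^TCw}=\av{k(x,y)^2}$ and $w^TQ^{-1}w\ge0$.

For the first term, let $S=\av{w_x\bar x^T}$. Differentiating the identity $\av w=0$ and using
\eqref{eq:basic} gives $\av{Dw}=-S$. The matrix
$Dw_x-\av{Dw}=\nabla^2v_x-\av{\nabla^2v}$ is symmetric, so its square has nonnegative trace. Hence
\[
\av{\tr((Dw)^2)}\ \ge\ \tr\big(\av{Dw}^2\big)=\sum_{i,j}S_{ij}S_{ji}=\av{k(x,y)\,k(y,x)} .
\]
Substituting both bounds in \eqref{eq:bochner}, we obtain
\begin{equation}\label{eq:lower}
\E u^2\ \ge\ \E\big[k(x,y)k(y,x)+k(x,y)^2\big]=\frac12\,\E\big[(k(x,y)+k(y,x))^2\big].
\end{equation}

On the other hand, $\nabla a(x,x)=-2CA\bar x$. We use \eqref{eq:ibp}, then
$C=\av{\bar y\bar y^T}$, and then the symmetry of $a$:
\[
\E[u\,a(x,x)]=2\,\E[w_x^TCA\bar x]=2\,\E[k(x,y)\,a(x,y)]
=\E\big[(k(x,y)+k(y,x))\,a(x,y)\big].
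\]
The Cauchy--Schwarz inequality and \eqref{eq:lower} complete the proof.
\end{proof}

\begin{lemma}\label{lem:dense}
If $\psi\in L^2$ is orthogonal to $Lv$ for all $v\in\cT$, then $\psi=b(z)+c(x)$ for some functions
$b$ and $c$.
\end{lemma}

\begin{proof}
We have $p_xw_x=\sum_yC_{xy}\nabla v_y$. The hypothesis therefore says that, in the sense of
distributions,
\begin{equation}\label{eq:system}
\dv\Big(\gamma\sum_xC_{xy}\nabla\psi_x\Big)=0\qquad\text{for every }y\in X.
\end{equation}
Since $\sum_xC_{xy}=0$, this system is unchanged if a function of $z$ is subtracted from $\psi$.

Fix $o\in X$. The functions $\tau_x=\psi_x-\psi_o$ are locally square integrable and satisfy
\eqref{eq:system}. The matrix $(C_{xy})_{x,y\neq o}$ is positive definite and smooth in $z$. After
multiplying by its inverse, \eqref{eq:system} expresses the Laplacian of each $\tau_x$ as a
combination, with smooth coefficients, of first derivatives of $\tau$. By local regularity for the
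Laplacian~\cite[Chapter 6]{Fol95}, $\tau\in H^s_{\rm loc}$ implies $\tau\in H^{s+1}_{\rm loc}$.
So $\tau$ is smooth.

It follows that $\psi^0=\psi-\av\psi=\tau-\av\tau$ is smooth. It also lies in $L^2$ and satisfies
\eqref{eq:system}. Put $w^0_x=\nabla\psi^0_x-\av{\nabla\psi^0}$. Then \eqref{eq:system} says that
$\E[w^0\cdot\nabla v]=0$ for all $v\in\cT$. Take $v=\chi^2\psi^0$, where $\chi(z)$ is smooth and
compactly supported. As $\av{w^0}=0$, we get
\[
\E\big[\chi^2|w^0|^2\big]=-2\,\E\big[\chi\,\psi^0\,\nabla\chi\cdot w^0\big],
\qquad\text{and so}\qquad
\E\big[\chi^2|w^0|^2\big]\le4\,\|\nabla\chi\|_\infty^2\,\E\big[(\psi^0)^2\big].
\]
Let $\chi\to1$ with $\|\nabla\chi\|_\infty\to0$. Then $w^0=0$, so
$\nabla\tau_x=w^0_x-w^0_o=0$. Each $\tau_x$ is thus a constant $c(x)$, and $\psi=\psi_o(z)+c(x)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
By Lemma~\ref{lem:dense}, $\phi$ is orthogonal to the orthogonal complement of the subspace $L\cT$.
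Hence $\phi$ lies in the closure of $L\cT$. Both sides of \eqref{eq:poincare} are continuous in
$\phi\in L^2$, so Lemma~\ref{lem:bochner} gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:concave}}

The case $|X|=1$ is trivial. By \eqref{eq:lip}, $\Psi_\mu$ is continuous, so it is enough to consider
positive definite matrices. Fix such a matrix $Q$ and a symmetric direction $A$.

The infimum defining $\Psi_\mu(Q)$ is attained. Indeed, the function being minimized is unchanged by
adding a constant to $h$, and it is at least $(\min_x\mu_x)(\max_xh_x-\min_xh_x)$. Let $h$ be a
minimizer. For $\eta\in\R^X$ and small $s$, put
\[
j(s)=J(Q+sA,\,h+s\eta)-\sum_x\mu_x(h_x+s\eta_x).
\]
Then $j(s)\ge\Psi_\mu(Q+sA)$, with equality at $s=0$. We will choose $\eta$ so that $j''(0)\le0$.

By \eqref{eq:heat}, $j''(0)=\E\big(\frac12\sum A_{ik}\partial_i\partial_k+\sum\eta_i\partial_i\big)^2f$.
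The derivatives of $f$ are the cumulants of $e_x$ under $p$. Besides $\nabla^2f=C$, we have
\[
\partial_i\partial_k\partial_lf=\av{\bar x_i\bar x_k\bar x_l},\qquad
\partial_i\partial_k\partial_l\partial_mf=\av{\bar x_i\bar x_k\bar x_l\bar x_m}
-C_{ik}C_{lm}-C_{il}C_{km}-C_{im}C_{kl}.
\]
Also $\tr(AC)=\av{a(x,x)}$ and $\tr(ACAC)=\av{a(x,y)^2}$. Collecting terms gives
\begin{equation}\label{eq:second}
4j''(0)=\E\phi^2-2\,\E\,a(x,y)^2,\qquad\text{where}\quad
\phi=a(x,x)+2\eta_x-\av{a(x,x)+2\eta_x}.
\end{equation}

Choose $\eta$ to minimize $\E\phi^2$, which is a finite-dimensional least squares problem. Since
$\av\phi=0$, the function $\phi$ is orthogonal to all functions of $z$. By the first-order condition
in $\eta$, it is then orthogonal to all functions of $x$ as well. In particular
$\E\phi^2=\E[\phi\,a(x,x)]$. Proposition~\ref{prop:poincare} now yields
$\E\phi^2\le2\,\E\,a(x,y)^2$, that is, $j''(0)\le0$.

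Consider a segment of positive definite matrices, parametrized by $s\in[0,1]$. We have shown that at
each interior point, $\Psi_\mu$ is touched from above by a smooth function with nonpositive second
derivative there. Suppose that $\Psi_\mu$ went below its chord $\ell$. For small $\ve>0$, the function
$\Psi_\mu-\ell+\ve s(1-s)$ would have an interior minimum. The touching function at that point would
then have second derivative at least $2\ve$, a contradiction. \qed

\subsection{Averaging over a group}

We will use concavity through the following corollary. For $O\subseteq X$ and $z\sim N(0,Q)$, write
$F_O(Q)=\E\log\sum_{x\in O}e^{z_x}$.

\begin{corollary}\label{cor:average}
Let $\cG$ and $\cK$ be groups of permutations of $X$. Suppose that the covariance $Q$ is invariant
under $\cK$, and let $\bar Q(x,y)=|\cG|^{-1}\sum_{g\in\cG}Q(gx,gy)$. Then
\[
F_X(\bar Q)\ \ge\ \sum_O\frac{|O|}{|X|}\,F_O(Q),
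\]
where $O$ ranges over the orbits of $\cK$. The same holds with $\E\max_{x\in O}z_x$ in place of
$F_O$ throughout.
\end{corollary}

\begin{proof}
Let $\mu$ be uniform, so that $\Psi_\mu$ is unchanged when $X$ is permuted. Taking $h=0$, and then
applying Theorem~\ref{thm:concave}, gives $F_X(\bar Q)\ge\Psi_\mu(\bar Q)\ge\Psi_\mu(Q)$.

The function $J(Q,\cdot)$ is convex and $\cK$-invariant. In the definition of $\Psi_\mu(Q)$ we may
therefore assume that $h$ takes a constant value $h_O$ on each orbit. Then $J(Q,h)\ge h_O+F_O(Q)$
for every $O$. Averaging with the weights $|O|/|X|$ proves the first claim. For the second, replace
$Q$ by $\beta^2Q$, divide by $\beta$, and let $\beta\to\infty$.
\end{proof}

\section{Mean-field spin glasses}\label{sec:sg}

We now prove Theorem~\ref{thm:limit}. Write $H_n(x)=nU(\nu_x)+z_x$ with $z$ centered. For each
profile $\nu$ that occurs in $X_n$, put
\[
\Phi_n(\nu)=\frac1n\,\E\log\sum_{x\in X_n:\ \nu_x=\nu}e^{z_x}.
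\]
By Jensen's inequality, $0\le\Phi_n(\nu)\le\log|\Sigma|+\|\xi\|_\infty/2$. We first reduce the free
energy to a single profile, and check that the profile may be perturbed.

\begin{lemma}\label{lem:profile}
As $n\to\infty$,
\[
\frac1n\,\E\log\sum_{x\in X_n}e^{H_n(x)}=\max_\nu\{\Phi_n(\nu)+U(\nu)\}+O\big(\sqrt{(\log n)/n}\big).
\]
\end{lemma}

\begin{proof}
There are at most $(n+1)^{|\Sigma|}$ profiles. By Gaussian concentration, the logarithm of the sum
over one profile is subgaussian about its mean, with variance proxy $n\|\xi\|_\infty$. The expected
maximum of these logarithms thus exceeds the largest mean by $O(\sqrt{n\log n})$. The logarithm of the
full sum exceeds their maximum by $O(\log n)$.
\end{proof}

\begin{lemma}\label{lem:cont}
There is a function $\omega$, with $\omega(\ve)\to0$ as $\ve\to0$, such that for all $n$ and all
profiles $\nu,\nu'$ of $X_n$,
\[
|\Phi_n(\nu)-\Phi_n(\nu')|\le\omega(\|\nu-\nu'\|_1).
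\]
\end{lemma}

\begin{proof}
Let $\ve=\|\nu-\nu'\|_1$. We may assume $\ve\le1$. Every $x$ with profile $\nu$ can be changed at
$\ve n/2$ sites into a configuration $T(x)\in X_n$ with profile $\nu'$. Then
$\|R_{T(x),T(y)}-R_{x,y}\|_1\le2\ve$. By \eqref{eq:lip}, replacing each $z_x$ by $z_{T(x)}$ changes
$\Phi_n(\nu)$ by at most the modulus of continuity of $\xi$ at $2\ve$.

Each point has at most $e^{n\mathsf H(\ve/2)}|\Sigma|^{\ve n/2}$ preimages under $T$, where
$\mathsf H$ is the binary entropy in nats. After the replacement, the free energy is therefore at most
$\Phi_n(\nu')+\mathsf H(\ve/2)+(\ve/2)\log|\Sigma|$. Exchanging $\nu$ and $\nu'$ gives the other bound.
\end{proof}

In the next lemma and its proof, $o(1)$ is a quantity that tends to zero when first $N\to\infty$ and
then $n\to\infty$. It is uniform over profiles and configurations.

\begin{lemma}\label{lem:super}
For every profile $\nu$ of $X_n$ there is a profile $\nu'$ of $X_N$ with $\|\nu'-\nu\|_1=o(1)$ and
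$\Phi_N(\nu')\ge\Phi_n(\nu)-o(1)$.
\end{lemma}

\begin{proof}
Obtain $\nu'$ by rescaling the part of $\nu$ in species $s$ to have mass $N_s/N$, and rounding. Since
$n_s/n$ and $N_s/N$ both tend to $\alpha_s>0$, we have $\|\nu'-\nu\|_1=o(1)$. Let $X$ be the set of
configurations in $X_N$ with profile $\nu'$.

Let $m=\min_s\lfloor N_s/n_s\rfloor$, so that $mn/N=1-o(1)$. Choose disjoint blocks of sites
$B_1,\ldots,B_m$, each containing $n_s$ sites of species $s$. Put an independent copy of the centered
$n$-site process on each block. Their sum is a process on $X$ with covariance
\[
Q(x,y)=\sum_{b=1}^m n\,\xi\big(R_{x|B_b,\,y|B_b}\big).
\]
Let $\cG$ be the group of permutations of the $N$ sites that preserve species. Let $\cK$ be the
subgroup that also preserves each block and fixes all sites outside the blocks. Both groups act on
$X$, and $Q$ is invariant under $\cK$. We compute the two sides of Corollary~\ref{cor:average}.

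Let $B$ be a random set of sites, formed by choosing $n_s$ sites uniformly from each species $s$.
Each entry of $R_{x|B,\,y|B}$ has variance at most $1/n$. Consequently
\begin{equation}\label{eq:sample}
\E\,\big\|R_{x|B,\,y|B}-R_{x,y}\big\|_1\le\frac{|\Sigma|^2}{\sqrt n}
+\sum_s\Big|\frac{n_s}n-\frac{N_s}N\Big|=o(1).
\end{equation}
Since $\xi$ is uniformly continuous,
$\bar Q(x,y)=mn\,\E\,\xi(R_{x|B,\,y|B})=N\big(\xi(R_{x,y})+o(1)\big)$. By \eqref{eq:lip},
\[
F_X(\bar Q)=N\big(\Phi_N(\nu')+o(1)\big).
\]

An orbit $O$ of $\cK$ is specified by the profile in each block and the spins outside the blocks. The
sum over $O$ factorizes, so $F_O(Q)=n\sum_b\Phi_n(\nu_{x|B_b})$ for any $x\in O$. Averaging over the
orbits amounts to taking $x$ uniform in $X$. For such an $x$, the profile of $x|B_b$ has the law of the
profile of $x_0|B$, for any fixed $x_0\in X$. By \eqref{eq:sample} with $x=y=x_0$, its expected
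distance from $\nu'$, and hence from $\nu$, is $o(1)$. Lemma~\ref{lem:cont} and the boundedness of
$\Phi_n$ give
\[
\sum_O\frac{|O|}{|X|}\,F_O(Q)=N\big(\Phi_n(\nu)+o(1)\big).
\]
The lemma now follows from Corollary~\ref{cor:average}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $f_n=\max_\nu\{\Phi_n(\nu)+U(\nu)\}$. Apply Lemma~\ref{lem:super} to a maximizing profile. As $U$
is uniformly continuous, we get $\liminf_Nf_N\ge f_n-\ve_n$ with $\ve_n\to0$. Hence
$\liminf f_n\ge\limsup f_n$, and Lemma~\ref{lem:profile} gives the first limit.

For every $\beta>0$, the process $\beta H_n$ is again a mean-field spin glass. Moreover,
$\beta^{-1}\log\sum_xe^{\beta H_n(x)}$ is within $\beta^{-1}n\log|\Sigma|$ of $\max_xH_n(x)$. Letting
$\beta\to\infty$ gives the second limit.
\end{proof}

\begin{remark}\label{rem:compact}
{\rm Suppose instead that each $\Sigma_s$ is a compact metric space with a prior, that $U$ and $\xi$ are
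weakly continuous, and that the sum over $X_n$ is an integral against the product prior. The free
energy still converges. To see this, partition each $\Sigma_s$ into finitely many cells of diameter at
most $\delta$, and round each spin to a fixed point of its cell. The mean and the covariance change by
$n\cdot o_\delta(1)$. The bound \eqref{eq:lip} holds equally for integrals, so the free energy per site
changes by $o_\delta(1)$, uniformly in $n$. The rounded model satisfies Definition~\ref{def:sg} once
null cells are discarded and the logarithms of the cell masses are added to $U$.}
\end{remark}

\section{Noisy comparisons aggregation}

Given noise variables $\zeta_{ij}$ and a penalty $c\ge0$, define
\[
V_n(c)=\max_\si\Big\{\sum_{(i,j)\in\Inv(\si)}\zeta_{ij}-c\,d_K(\si)\Big\}\ \ge\ 0 .
\]
In the noisy comparisons model we take $\zeta_{ij}=2\la-q_{ij}$. These variables are independent and
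centered, are bounded by $2$, and have variance $1-4\la^2$. Since
$\up(\pi)-\up(\si)=-\sum_{\Inv(\si)}q_{ij}$, we have
\begin{equation}\label{eq:V}
V_n(2\la)=\up(\pi)-\min_\si\up(\si),
\end{equation}
and the maximizers in $V_n(2\la)$ are exactly the optimal orders. Using an optimal order $\si$ as a
candidate in $V_n(2\la\pm\ve)$, for $0<\ve\le2\la$, shows that
\begin{equation}\label{eq:deriv}
\frac{V_n(2\la)-V_n(2\la+\ve)}{\ve}\ \le\ d_K(\si)\ \le\ \frac{V_n(2\la-\ve)-V_n(2\la)}{\ve}.
\end{equation}
It thus suffices to find the asymptotics of $V_n$. Changing one outcome changes $V_n$ by at most $2$,
so the Efron--Stein inequality gives
\begin{equation}\label{eq:var}
\textup{Var}\,V_n(c)=O(n^2).
\end{equation}

\subsection{The noise near the true order}

For a set $E$ of pairs and a real number $w\ge1$, let
\[
Y(E,w)=\max_{\si:\ d_K(\si)\le nw}\ \sum_{(i,j)\in\Inv(\si)\cap E}\zeta_{ij}\ \ge\ 0 .
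\]
Cut $1,\ldots,n$ into consecutive intervals of length $\ell$, the last one possibly shorter. Let
$E_\ell$ be the set of pairs whose members lie in different intervals. Part (a) below is in the spirit
of the counting argument in~\cite{BM09} and the entropy bounds in~\cite{MWR18}. Part (b) is what
allows us to separate the intervals.

\begin{lemma}\label{lem:noise}
There are a constant $C_0\ge1$ and a nonincreasing function $\epsilon$, tending to $0$ at infinity,
with the following property. Let the $\zeta_{ij}$ be independent and centered, and either bounded by
$2$ or standard Gaussian. Then:
\begin{enumerate}[(a)]
\item For every $E$, we have $\E Y(E,w)\le C_0n\sqrt w$ and $\P[Y(E,w)>C_0n\sqrt w]\le2e^{-n}$.
\item $\E Y(E_\ell,w)\le\epsilon(\ell/w)\,n\sqrt w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho(\si,\tau)^2$ be the number of pairs in $E$ on which $\si$ and $\tau$ disagree. The sum in the
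definition of $Y$ vanishes at the identity and has subgaussian increments with respect to $\rho$. Its
index set has diameter at most $\sqrt{2nw}$. Let $\mathcal N(t)$ be the covering number of this set at
radius $t$, and put $I=\int_0^{\sqrt{2nw}}\sqrt{\log\mathcal N(t)}\,dt$. Dudley's
inequality~\cite[Section 8.1]{Ver18} says that $\E Y=O(I)$, and that $Y=O(I+\sqrt n\sqrt{2nw})$ with
probability at least $1-2e^{-n}$.

We build covers by rounding the displacements $D_i=\si(i)-i$. By Claim~\ref{cl:dg},
$\sum_i|D_i|\le2nw$. We also use a generating function bound: for every $t\in(0,1)$,
\begin{equation}\label{eq:count}
\#\{k\in\mathbb Z^a:\ \|k\|_1\le b\}\le t^{-b}\Big(\frac{1+t}{1-t}\Big)^a .
\end{equation}

\smallskip\noindent
(a) Fix $0<\delta\le1$. Encode $\si$ by rounding each $D_i/(\delta w)$ toward zero. The code has
$\ell_1$-norm at most $2n/\delta$. By \eqref{eq:count} with $t=e^{-\delta}$, there are at most
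$(30/\delta)^n$ codes.

If $\si$ and $\tau$ have the same code, then $|\si(i)-\tau(i)|<2\delta w$ for all $i$. They can then
disagree only on pairs with $|\si(i)-\si(j)|<4\delta w$, and there are at most $4\delta wn$ such
pairs. Therefore
\begin{equation}\label{eq:entropy}
\log\mathcal N\big(2\sqrt{\delta nw}\big)\le n\log(30/\delta).
\end{equation}
It follows that $I=O(n\sqrt w)$, which proves (a).

\smallskip\noindent
(b) Fix $0<\delta\le1/8$, and suppose that $T=\sqrt{\ell/w}\ge2$. Call an item {\em near} if some item
of another interval is within distance $Tw$ of it. There are at most $2nTw/\ell=2n/T$ near items. Now
encode $\si$ by rounding toward zero $D_i/(\delta w)$ for near items, and $D_i/(\delta Tw)$ for the
others.

Apply \eqref{eq:count} to the near items with $t=e^{-1/T}$, and to the others with $t=1/T$. The
logarithm of the number of codes is at most
\[
n\Big(\frac{2}{\delta T}+\frac{2\log(3T)}{T}+\frac{2\log T}{\delta T}+\log\frac{T+1}{T-1}\Big)
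=:n\,r(\delta,T).
\]
For fixed $\delta$, we have $r(\delta,T)\to0$ as $T\to\infty$.

Suppose that $\si$ and $\tau$ have the same code and disagree on a pair $(i,j)\in E_\ell$. As in (a),
at most $4\delta wn$ such pairs consist of two near items. For any other such pair, $j-i>Tw$ and
$|\si(i)-\si(j)|<4\delta Tw\le Tw/2$. One of the two items therefore has displacement more than
$Tw/4$ in absolute value. At most $8n/T$ items have such a displacement, and each has at most
$8\delta Tw$ possible partners. Altogether $\rho(\si,\tau)^2\le68\,\delta nw$.

Use \eqref{eq:entropy} for radii below $\sqrt{68\,\delta nw}$, and the new cover for larger radii. This
gives
\[
I=O\Big(\sqrt{\delta\log(1/\delta)}+\sqrt{r(\delta,T)}\Big)\,n\sqrt w .
\]
Let $T\to\infty$ and then $\delta\to0$. Together with (a) for bounded $T$, this proves (b).
\end{proof}

\subsection{The critical window}

\begin{proposition}\label{prop:window}
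There is a convex nonincreasing function $\Gamma:[0,\infty)\to[0,\infty)$ with the following property.
For each $n$, let the $\zeta_{ij}$ be standard Gaussian, or else independent, centered and bounded by
$2$, with a common variance that tends to $1$. If $c_n\ge0$ and $c_n\sqrt n\to\theta$, then
$\E V_n(c_n)/n^{3/2}\to\Gamma(\theta)$.
\end{proposition}

\begin{proof}
We begin with Gaussian noise and $c=\theta/\sqrt n$. For $x\in\R^n$ put
\[
S(x)=\sum_{i<j}(c-\zeta_{ij})\sgn(x_j-x_i).
\]
Viewing orders as vectors, let $S^*=\max_\si S(\si)$. Then $2\,\E V_n(c)=\E S^*-c\binom n2$, so we must
show that $\E S^*/n^{3/2}$ converges. Fix an integer $k\ge2$, and let $S_k^*$ be the maximum of $S$
over $\{1,\ldots,k\}^n$.

\smallskip\noindent
{\em Rounding the positions.} If ties in $x$ are broken in two opposite ways, then $S(x)$ is the
average of $S$ over the two resulting orders. Hence $S_k^*\le S^*$.

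Conversely, given $\si$, let $x_i=\lceil k\si(i)/n\rceil$. This divides the items into buckets of size
at most $\lceil n/k\rceil$. The difference $S(\si)-S(x)$ is a sum over the at most $n^2/k$ pairs that
share a bucket, and its deterministic part is at most $cn^2/k$.

For a fixed $x$, consider the maximum of the random part over all orders within the buckets. Its mean
is at most $2C_0n\sqrt{\lceil n/k\rceil}$, by Lemma~\ref{lem:noise}(a) applied in each bucket with $w$
equal to the bucket size. It is an $(n/\sqrt k)$-Lipschitz function of the Gaussians. Maximizing over
the at most $k^n$ choices of $x$ adds at most $n\sqrt{2n(\log k)/k}$ to the mean. So for $n\ge k$,
\begin{equation}\label{eq:round}
0\le\frac{\E S^*-\E S_k^*}{n^{3/2}}\le\frac\theta k+O\Big(\sqrt{\frac{\log k}{k}}\Big).
\end{equation}

\smallskip\noindent
{\em Rounding the truth.} Let $t_i=\lceil ki/n\rceil$, and define
\[
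H_n(x)=\frac{\theta}{n}\sum_{i<j}\sgn(t_j-t_i)\sgn(x_j-x_i)
-\frac1{\sqrt n}\sum_{i<j}\zeta_{ij}\sgn(x_j-x_i).
\]
Then $|H_n(x)-S(x)/\sqrt n|\le\theta n/k$. Regard $(t_i,x_i)$ as the spin at site $i$, and $t_i$ as its
species. The mean of $H_n$ is $n$ times a fixed quadratic function of the profile. Its covariance is
$n\xi(R)$, with $\xi$ given by \eqref{eq:xi} in the second coordinates. Thus $H_n$ is a mean-field spin
glass, and $\E\max H_n/n$ converges by Theorem~\ref{thm:limit}.

By \eqref{eq:round}, the upper and lower limits of $\E S^*/n^{3/2}$ differ by a quantity that tends to
zero with $1/k$. They are therefore equal. This defines $\Gamma(\theta)$. It inherits convexity,
monotonicity and nonnegativity from $V_n$.

\smallskip\noindent
{\em General noise.} Changing $c$ by $o(n^{-1/2})$ changes $V_n$ by $o(n^{3/2})$. By scaling, the limit
is also the same for Gaussians whose variance tends to $1$.

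For bounded variables we use Lindeberg's replacement method, as in~\cite{CH06}. The function
\[
\beta^{-1}\log\sum_\si\exp\Big(\beta\sum_{(i,j)\in\Inv(\si)}(\zeta_{ij}-c)\Big)
\]
is within $\beta^{-1}n\log n$ of $V_n(c)$. Its third derivative in each $\zeta_{ij}$ is at most
$\beta^2$ in absolute value. Replacing the variables one at a time by Gaussians of the same variance
thus changes its mean by $O(n^2\beta^2)$. With $\beta=n^{-1/3}$, the total error is
$O(n^{4/3}\log n)=o(n^{3/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
By Proposition~\ref{prop:window} and \eqref{eq:var}, $V_n(c_n)/n^{3/2}\to\Gamma(\theta')$ in
probability whenever $c_n\sqrt n\to\theta'$. Part (a) follows from \eqref{eq:V}.

For (b), take $\ve=\delta/\sqrt n$ in \eqref{eq:deriv}, with $0<\delta<\theta$. With probability
$1-o(1)$, all optimal orders satisfy
\[
\frac{\Gamma(\theta)-\Gamma(\theta+\delta)}{\delta}-o(1)\ \le\ \frac{d_K(\si)}{n^2}\ \le\
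\frac{\Gamma(\theta-\delta)-\Gamma(\theta)}{\delta}+o(1).
\]
Now let $\delta\to0$.

When $\la=0$, the variable $\up(\pi)$ has mean $\frac12\binom n2$ and standard deviation $O(n)$. The
first assertion of (c) thus follows from (a). For the formula, note that $M_n=2\,\E V_n(0)$ for
Gaussian noise. Hence $a_n=M_n/(n\sqrt{n-1})$ tends to $2\Gamma(0)$.

Let $N=mn$, let $X$ be the set of orders of $N$ items, and divide the items into $m$ blocks of size
$n$. Let $Q$ be the covariance of $\sum\zeta_{ij}\sgn(\si(j)-\si(i))$, where only pairs within a block
are summed. Let $\cG$ consist of all relabelings of the items, and $\cK$ of those that preserve each
block. On every orbit of $\cK$ the blocks can be ordered freely, so the expected maximum is $mM_n$.

After a random relabeling, a given pair lies within a block with probability $(n-1)/(N-1)$. So
$\bar Q$ is $(n-1)/(N-1)$ times the covariance of the sum over all pairs.
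Corollary~\ref{cor:average} gives
\[
\sqrt{\frac{n-1}{N-1}}\;M_N\ge m\,M_n,\qquad\text{that is,}\qquad a_{mn}\ge a_n .
\]
Letting $m\to\infty$, we conclude that $2\Gamma(0)=\sup_na_n\ge a_2>0$.
\end{proof}

\subsection{The distance from the true order to optimal orders}

We now assume that $\la\to0$ and $\la\sqrt n\to\infty$, and that $\zeta_{ij}=2\la-q_{ij}$. Define
\[
K=\sup_{\theta>0}\theta\,\Gamma(\theta).
\]
Since $\Gamma(0)>0$ and $\Gamma(\theta)\ge\Gamma(0)-\theta/2$, we have $K>0$.

\begin{lemma}\label{lem:blocks}
The constant $K$ is finite and equals $\lim_{\theta\to\infty}\theta\,\Gamma(\theta)$. For every fixed
$t>0$ and $c=2t\la$, we have $c\,V_n(c)/n\to K$ in probability.
\end{lemma}

\begin{proof}
Fix $\theta>0$ and let $\ell=\lceil\theta^2/c^2\rceil$. Then $\ell\to\infty$ and $\ell/n\to0$. Cut the
items into intervals of length $\ell$. Let $W$ be the sum, over the intervals, of the maximum that
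defines $V(c)$ for that interval alone.

By Proposition~\ref{prop:window}, each full interval contributes $(\Gamma(\theta)+o(1))\ell^{3/2}$ to
$\E W$, and the last interval contributes no more than a full one. The intervals are independent, so
\eqref{eq:var} gives $\textup{Var}\,W=O(n\ell)=o(n^2/c^2)$. Hence
\begin{equation}\label{eq:W}
c\,W/n\to\theta\,\Gamma(\theta)\qquad\text{in probability}.
\end{equation}
Concatenating the best orders of the intervals shows that $V_n(c)\ge W$.

For the upper bound we first locate the maximizer. Put $w_j=2^j(2C_0/c)^2$ for
$0\le j\le\lceil\log_2n\rceil$, and apply Lemma~\ref{lem:noise}(a) to the set of all pairs for each
$j$. With probability $1-o(1)$ all of these bounds hold. In that case an order with
$nw_{j-1}<d_K(\si)\le nw_j$, for some $j\ge1$, has value less than
\[
C_0n\sqrt{w_j}-\frac{c\,nw_j}{2}\le0 .
\]
The identity has value $0$, so every maximizer satisfies $d_K(\si)\le nw_0$.

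Split the inversions of a maximizer into those within an interval and those in $E_\ell$. Dropping the
penalty on the latter, we obtain
\[
V_n(c)\le W+Y(E_\ell,w_0).
\]
Let $e(\theta)=2C_0\,\epsilon\big(\theta^2/(2C_0)^2\big)$, which we may take to be positive. It tends to
$0$ as $\theta\to\infty$. By Lemma~\ref{lem:noise}(b), $c\,\E Y(E_\ell,w_0)/n\le e(\theta)$. Markov's
inequality and \eqref{eq:W} show that, with probability at least $1-\sqrt{e(\theta)}-o(1)$,
\begin{equation}\label{eq:sandwich}
c\,V_n(c)/n\le\theta\,\Gamma(\theta)+\sqrt{e(\theta)}+o(1).
\end{equation}

For every $\theta'>0$, the lower bound gives $c\,V_n(c)/n\ge\theta'\Gamma(\theta')-o(1)$ with
probability $1-o(1)$. Comparing with \eqref{eq:sandwich}, we find that
$K\le\theta\,\Gamma(\theta)+\sqrt{e(\theta)}$ whenever $e(\theta)<1$. So $K$ is finite and
$\theta\,\Gamma(\theta)\to K$. Letting $\theta\to\infty$ in the two bounds proves the convergence of
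$c\,V_n(c)/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Set $\kappa=K/4$. By \eqref{eq:V} and Lemma~\ref{lem:blocks} with $t=1$, with probability $1-o(1)$
every optimal order satisfies
\[
\up(\pi)-\up(\si)=(K+o(1))\,\frac{n}{2\la}=(2\kappa+o(1))\,\frac n\la .
\]
Next fix $0<\delta<1$ and take $\ve=2\la\delta$ in \eqref{eq:deriv}. Apply Lemma~\ref{lem:blocks} with
$t=1-\delta$, $1$ and $1+\delta$. With probability $1-o(1)$, all optimal orders satisfy
\[
\frac{K}{1+\delta}-o(1)\ \le\ \frac{4\la^2}{n}\,d_K(\si,\pi)\ \le\ \frac{K}{1-\delta}+o(1).
\]
Since $\delta$ is arbitrary, $d_K(\si,\pi)=(\kappa+o(1))\,n/\la^2$.
\end{proof}

\end{document}
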